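\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\bu}{\mathbf u}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\Df}{D_t^\flat}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Two-dimensional deep gravity-capillary waves half a derivative above scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional gravity-capillary water wave system in infinite depth is locally well-posed on the line, for data of any size with slope in $H^{s+1/2}$ and surface velocity in $H^s$, whenever $s>\frac12$. The previous threshold was $s>1$, and scaling corresponds to $s=0$. The solution map is Lipschitz in a weaker norm. We also prove that well-posedness in this form fails for $0\le s<\frac38$.
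\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns an inviscid, incompressible and irrotational planar fluid of infinite depth. It moves under gravity $g\ge0$ and under surface tension, whose coefficient is normalized to one. At time $t$ the fluid lies below the graph $y=\eta(t,x)$, $x\in\R$, and its velocity is the gradient of a harmonic potential $\phi$. The surface moves with the fluid, and the pressure there is $-\kappa$, where $\kappa=\partial_x(\eta_x/\sqrt{1+\eta_x^2})$.

Let $\psi$ be the trace of $\phi$ and let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. In the formulation of Zakharov \cite{Za} and Craig-Sulem \cite{CS}, the pair $\bu=(\eta,\psi)$ solves
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t+g\eta-\kappa+\frac12\psi_x^2-\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}=0 .
\end{equation}
Set $\cH^s=H^{s+1/2}\times H^s$. We measure regularity by the condition $\partial_x\bu\in\cH^s$, so that $s$ is the Sobolev index of the velocity on the surface, as in \cite{Wan}. The scaling
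\begin{equation}\label{scaling}
(\eta,\psi)\mapsto(\lambda^{-1}\eta,\lambda^{-1/2}\psi)(\lambda^{3/2}t,\lambda x)
\end{equation}
preserves the system when $g=0$, and the critical index is $s=0$. Throughout, \emph{smooth} means of class $H^\infty$ in space, together with all time derivatives.

\subsection{Water waves in arclength coordinates}
We use the arclength and tangent angle variables, as in \cite{HLS,AmM,CHS}. Parametrize the surface $z=x+i\eta$ by $\alpha=x+\int_{-\infty}^x(\sqrt{1+\eta_x^2}-1)\,dx'$. Then $z_\alpha=e^{i\theta}$ and $\kappa=\theta_\alpha$. Write the fluid velocity on the surface as $(V+iU)e^{i\theta}$. Thus $V=\psi_\alpha$ and $U=G\psi$, where $G$ without an argument denotes the outward normal derivative of the harmonic extension.

We have $z_t=(\gamma+iU)e^{i\theta}$ for a real function $\gamma$. Differentiating this relation and Bernoulli's law in $\alpha$ gives
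\begin{equation}\label{arc}
\gamma=\int_{-\infty}^\alpha U\kappa,\qquad \theta_t=U_\alpha+\gamma\kappa,\qquad
V_t=\kappa_\alpha-g\sin\theta+\pa\big(\gamma V+\tfrac12U^2-\tfrac12V^2\big).
\end{equation}
With the advection velocity $b=V-\gamma$ and the material derivative $D_t=\partial_t+b\pa$, this reads
\begin{equation}\label{mat}
D_t\theta=U_\alpha+V\kappa,\qquad D_tV=\kappa_\alpha-g\sin\theta+UD_t\theta .
\end{equation}

For a solution $(\dot\eta,\dot\psi)$ of the linearization of \eqref{ww}, let $n=\dot\eta\cos\theta$ be the normal displacement and let $\varphi=\dot\psi-\dot\eta\,\phi_y$ be the good unknown. Then
\begin{equation}\label{lin}
n_t+(bn)_\alpha=G\varphi,\qquad D_t\varphi=n_{\alpha\alpha}+(\kappa^2-a)n,\qquad a=D_tU+VD_t\theta+g\cos\theta .
\end{equation}
The first equation is the shape derivative formula of \cite{La}. The second is the variation of Bernoulli's law: the curvature varies by $n_{\alpha\alpha}+\kappa^2n$, and $-a$ is the normal derivative of the pressure. For the variation generated by time translation, the first equation becomes
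\begin{equation}\label{Ut}
U_t+(bU)_\alpha=G\big(\kappa-g\eta-\tfrac12(U^2+V^2)\big).
\end{equation}

\subsection{Earlier results}
The local theory for regular data goes back to Yosihara \cite{Yo} and Beyer-G\"unther \cite{BG}; see also \cite{AmM}. Alazard-Burq-Zuily \cite{ABZ1} used a paradifferential symmetrization to obtain well-posedness for $s>\frac32$. Strichartz estimates then lowered the threshold on the line. De Poyferr\'e-Nguyen \cite{PN2} reached $s>\frac{27}{20}$, Ai \cite{Ai} reached $s>\frac97$, and Nguyen \cite{Ng} reached $s>\frac54$.

The lowest threshold known to us is due to Wan \cite{Wan}, who built on the modified energies of \cite{IT1,AIT}. His result is stated for the holomorphic counterparts $(\mathbf W,R)$ of the slope and the velocity.

\begin{theorem}[\cite{Wan}]\label{t:wan}
For $s>1$, the differentiated water wave system is locally well-posed on $\R$ and on $\mathbb T$ for data $(\mathbf W,R)\in\cH^s$ which are small in $C^\epsilon\times C^\epsilon$.
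\end{theorem}

In the other direction, the solution map is not uniformly continuous in the top norm \cite{Sa}, and at low regularity it is not $C^3$ \cite{CMSW}. The natural quantitative form of well-posedness is therefore a Lipschitz bound in a weaker norm.

\subsection{The main results}
We begin with the a priori estimates.

\begin{theorem}\label{t:est}
Let $\frac12<s_0\le\frac32$ and $M_0>0$. There are $T,C>0$ such that the following holds for every smooth solution $\bu$ of \eqref{ww} on $[0,T']\subset[0,T]$ with $\|\partial_x\bu(0)\|_{\cH^{s_0}}\le M_0$.
\begin{enumerate}
\item For $s_0\le\sigma\le\frac53$ we have $\|\partial_x\bu(t)\|_{\cH^\sigma}\le C\|\partial_x\bu(0)\|_{\cH^\sigma}$.
\item Every smooth solution $\dot\bu$ of the system linearized at $\bu$ satisfies $\|\dot\bu(t)\|_{\cH^0}\le C\|\dot\bu(0)\|_{\cH^0}$.
\end{enumerate}
\end{theorem}

They lead to our main result.

\begin{theorem}\label{t:lwp}
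Let $\frac12<s_0\le s\le\frac32$ and $M_0>0$. There are $T,C>0$, depending only on $g,s_0,M_0$, such that the following holds for all data $\bu_0\in\cH^{s+1}(\R)$ with $\|\partial_x\bu_0\|_{\cH^{s_0}}\le M_0$.
\begin{enumerate}
\item The system \eqref{ww} has a solution $\bu\in C([0,T];\cH^{s+1})$ with $\bu(0)=\bu_0$. It is smooth if $\bu_0$ is smooth, and in general it is the unique limit of smooth solutions.
\item The map $\bu_0\mapsto\bu$ is continuous from $\cH^{s+1}$ to $C([0,T];\cH^{s+1})$.
\item Any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{[0,T]}\|\bu^1(t)-\bu^2(t)\|_{\cH^0}\le C\|\bu^1(0)-\bu^2(0)\|_{\cH^0}.
\end{equation}
\end{enumerate}
\end{theorem}

Since \cite{ABZ1} covers $s>\frac32$, the system is locally well-posed for $(\eta,\psi)\in H^{2+\epsilon}\times H^{3/2+\epsilon}$ for every $\epsilon>0$. On the line this is half a derivative below Theorem \ref{t:wan}, and no smallness is required. In particular, the initial curvature may be unbounded. As in \cite{ABZ1,Ng} we take $\eta,\psi\in L^2$, but the lifespan does not depend on these $L^2$ norms.

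It is natural to ask whether the same statement holds down to the scaling index. It does not.

\begin{theorem}\label{t:fail}
Let $0\le s<\frac38$. There are no constants $T,M_0,C>0$ such that all smooth data with $\|\bu_0\|_{\cH^{s+1}}\le M_0$ generate smooth solutions on $[0,T]$ which satisfy \eqref{lip}.
\end{theorem}

The optimal index in Theorem \ref{t:lwp} therefore lies in $[\frac38,\frac12]$. We have not determined it, and Theorem \ref{t:fail} does not exclude merely continuous dependence for $s<\frac38$. Our proof uses transversality on the line and gives nothing new on $\mathbb T$.

The proof of Theorem \ref{t:est} rests on the following points.
\begin{itemize}
\item In arclength coordinates the principal part has constant coefficients. We expand the operator $G$ by testing holomorphic functions against Cauchy wavelets. The remainders are then bounded pointwise, for any slope.
\item We remove the quadratic terms other than transport by a good unknown \cite{La,AM} and by bounded paradifferential normal forms \cite{IT1,AIT,Wan}. The resulting cubic terms lose half a derivative. We recover it from bilinear $L^2$ estimates, so no quartic correction is needed. Combining the resonance relation with a space-time $L^2$ bound for the equation is in the spirit of \cite{MV,MPV}.
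\item The bilinear estimates come from density-flux identities, following Ifrim-Tataru \cite{IT2} and the div-curl method of Zhou and collaborators (see \cite{SZ}).
\item Waves of the same frequency $\lambda$ are not transversal. For them we prove an $L^4$ estimate by subdividing frequency down to the scale $\lambda^{1/2}$, and by subdividing time as in \cite{Ta}. This step closes when $s>\frac12$.
\end{itemize}

\subsection{The organization of the article}
Appendix \ref{s:app} defines the function spaces and proves the product estimates. It is independent of the rest and can be read first. Section \ref{s:bounds} contains the bounds for $G$, $U$ and $\gamma$. The two parts of Theorem \ref{t:est} are proved in Sections \ref{s:full} and \ref{s:lin}. Theorem \ref{t:lwp} is proved in Section \ref{s:lwp}, and Theorem \ref{t:fail} in Section \ref{s:fail}.

\section{Bounds for the auxiliary functions}\label{s:bounds}

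We may decrease $s_0$, so we assume
\[
s_0=\tfrac12+4\epsilon,\qquad r=\tfrac12+2\epsilon,\qquad 0<\epsilon\le\tfrac1{100}.
\]
Let $\Lambda$ be a smooth, even, positive multiplier equal to $|D|^{1/2}$ at frequencies $|\xi|\ge1$, and put $u=V-i\Lambda\theta$. In Sections \ref{s:bounds}--\ref{s:lin} we consider a smooth solution on $[0,T]$, $T\le1$, under the bootstrap assumptions
\begin{equation}\label{boot}
\|u\|_{X^{s_0}}\le M,\qquad |\theta|\le\theta_*<\pi/2 .
\end{equation}
They imply
\[
\|u_\mu\|_Y\lesssim\mu^{-2\epsilon},\qquad \|\theta_\mu\|_Y\lesssim\mu^{-r},\qquad \|\kappa\|_E\lesssim1.
\]
Implicit constants may depend on $M,\theta_*,g,\epsilon$. The letter $C_0$ denotes constants which depend only on $\epsilon$.

The parameters are chosen in the following order. First, $\delta$ is a small absolute dyadic constant. Next, $\mu_0$ is a large dyadic number depending on $M$ and $\theta_*$, and $\lambda_0=\delta^{-2}\mu_0$. Finally, $T$ is small depending on $\mu_0$. We write $o(1)$ for a quantity which these choices make as small as we wish. We also set
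\[
f^\flat=P_{\le\mu_0}f,\qquad f^\sharp=f-f^\flat,\qquad \Df=\partial_t+b^\flat\pa,\qquad \cP=\Df+i|D|^{3/2}.
\]

\subsection{Holomorphic functions on the surface}
For a smooth real function $\varphi$, let $q=\varphi+i\chi$ be the trace of the function in the Hardy space of the fluid domain whose real part is $\varphi$. Then $G\varphi=-\chi_\alpha$. Cauchy's theorem gives $\int q^2e^{i\theta}d\alpha=\int q_\alpha^2e^{-i\theta}d\alpha=0$. Taking real parts, we get at each time
\begin{equation}\label{rellich}
\|\chi\|_{L^2_\alpha}\lesssim\|\varphi\|_{L^2_\alpha},\qquad \|G\varphi\|_{L^2_\alpha}\lesssim\|\varphi_\alpha\|_{L^2_\alpha}.
\end{equation}
In particular $\|U\|_E+\|\gamma\|_{L^\infty}\lesssim1$. We also have the identities
\begin{equation}\label{qid}
q=2P_-\varphi+2i\im P_+q,\qquad G\varphi=|D|\varphi-2\pa\im P_+q .
\end{equation}

Let $\Delta_hf=f(\cdot+h)-f$. Given $\lambda$, the notation $|F|\prec|\Delta f||\Delta^2f'|$ means that $|F|$ is bounded by an integral of products of translates of $|\Delta_{h_1}f|$ and $|\Delta_{h_2}\Delta_{h_3}f'|$, against a positive measure for which $\prod_j\langle\lambda h_j\rangle^2$ has bounded integral. We use the same notation for other products of differences. In each of our norms, a difference which falls on a piece of frequency $\mu$ then contributes the factor $\min(1,\mu/\lambda)$. For instance, $\Delta\theta$ contributes $\lambda^{-r}$ in $Y$.

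\begin{lemma}\label{l:hol}
There is $\lambda_1\lesssim1$ such that for $\lambda\ge\lambda_1$ we have $|P_\lambda^+q|\prec|\Delta\theta||\Delta q|$. Moreover, $P^+_\lambda q=P_\lambda^+\cB(\theta,q_\alpha)+\rho_\lambda$, where
\begin{equation}\label{rho}
|\rho_\lambda|\prec|\Delta\theta|^2|\Delta q|,\qquad
|\rho_\lambda|\prec|\Delta\theta||\Delta^2\theta||\Delta q|+|\Delta\theta|^2|\Delta^2q| .
\end{equation}
Here $\cB$ is a bilinear multiplier depending on $\lambda$. If $\theta$ and $q_\alpha$ have frequencies $\mu$ and $\nu$, the corresponding part of $P^+_\lambda\cB$ has the following form.
\begin{enumerate}
\item[(a)] If $\nu\le\delta\mu$, it is given by the symbol $(\xi_1+\xi_2)^{-1}$, up to a block of size $\nu\lambda^{-2}$.
\item[(b)] If $\mu\le\delta\nu$, it is a block of size $\mu\lambda^{-2}$ which involves only $P_+q$.
\item[(c)] Otherwise it is a block of size $\mu^{-1}$.
\end{enumerate}
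\end{lemma}

\begin{proof}
Fix $\alpha$ and let
\[
\zeta(h)=e^{-i\theta(\alpha)}(z(\alpha+h)-z(\alpha))=\int_0^he^{i\Delta_{h'}\theta}\,dh'.
\]
We have $|\zeta(h)|\ge|h|\cos\theta_*$ and $|\zeta(h)-h|\lesssim|h|^{3/2}$. Hence $|\lambda\zeta(h)-i|\gtrsim\langle\lambda h\rangle$ for all real $\lambda\ge\lambda_1$. In particular the normal segment from $z(\alpha)$ to $z(\alpha)+ie^{i\theta(\alpha)}/\lambda$ lies above the fluid. Cauchy's theorem therefore gives
\[
\int\lambda(\lambda\zeta(h)-i)^{-100}\,\zeta'(h)\,\Delta_hq\,dh=0 .
\]
Put
\[
k(h)=\lambda(\lambda h-i)^{-100},\qquad y=\frac{\lambda(\zeta(h)-h)}{\lambda h-i},\qquad \Theta=\int_0^h\Delta_{h'}\theta\,dh'.
\]
Then $|y|\le2$ and $|1+y|\gtrsim1$. On this set $(1+y)^{-100}$ agrees with a smooth compactly supported function of $y$. Taylor's formula gives
\[
k(h)(1+y)^{-100}e^{i\Delta_h\theta}=k+i\partial_h(k\Theta)+k\mathcal R .
\]
The function $\mathcal R$ vanishes to second order in the quantities $\Delta_{h'}\theta$, $h'\in[0,h]$. Thus $|\mathcal R|$ is bounded by $|\Delta_h\theta|^2$ plus the mean of $|\Delta_{h'}\theta|^2$ over $[0,h]$. In the same way, a difference of $\mathcal R$ in $\alpha$ is bounded by means of products $|\Delta\theta||\Delta^2\theta|$.

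Let $m(\xi)=\int k(h)e^{i\xi h}dh=c(\xi/\lambda)_+^{99}e^{-\xi/\lambda}$, where $c\ne0$. We have shown that
\[
m(D)q=-i\int\partial_h(k\Theta)\,\Delta_hq\,dh-\int k\mathcal R\,\Delta_hq\,dh .
\]
Apply the multiplier $P_\lambda^+/m(D)$, whose kernel is a Schwartz function at scale $\lambda^{-1}$ with mean zero. This gives the bound for $P_\lambda^+q$ and the first bound in \eqref{rho}. Since the mean is zero, we may take one more difference in $\alpha$, which gives the second bound.

Integrating by parts in $h$, we find that $\cB$ has the symbol
\[
\frac1{m(\xi_1+\xi_2)}\Big(\frac{m(\xi_1+\xi_2)-m(\xi_2)}{\xi_1}-m'(\xi_2)\Big),\qquad \xi_1+\xi_2\sim\lambda .
\]
Now (a) follows from the vanishing of $m$ at the origin, (b) from Taylor's formula, and (c) from the decay of $m$.
\end{proof}

\subsection{Space-time bounds}
We start with the first order expansion of $G$.

\begin{lemma}\label{l:G}
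For $0\le\varrho\le\frac14$,
\[
\big\|\lambda^{\varrho+1/4}\|q_\lambda\|_S\big\|_{\ell^2_\lambda}+\|q-2P_-\varphi\|_{L^2H^{\varrho+3/4}}+\|(G-|D|)\varphi\|_{L^2H^{\varrho-1/4}}\lesssim\|\varphi\|_{X^\varrho}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:hol} and \eqref{holder}, for $\lambda\ge\lambda_1$,
\[
\|P_\lambda^+q\|_S+\|P_\lambda^+q\|_{L^2}\lesssim\lambda^{-r}\sum_\mu\min(1,\mu/\lambda)\|q_\mu\|_S .
\]
For bounded $\lambda$ we use $\|q_\lambda\|_S\le\|q_\lambda\|_{L^4}\lesssim\|\varphi\|_E$, which follows from \eqref{rellich}. Insert these bounds in \eqref{qid} and sum in $\ell^2$ with the weight $\lambda^{\varrho+1/4}$. After enlarging $\lambda_1$, the factor $\lambda^{-r}$ allows us to absorb the terms in $q$ on the right. This bounds the first term, and the other two follow.
\end{proof}

Next we consider the normal velocity. In the next two lemmas, $s_0\le\sigma\le\frac53$.

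\begin{lemma}\label{l:U}
We have
\begin{equation}\label{Ubd}
\|U\|_{X^\sigma}+\|U-HV\|_{L^2H^{\sigma+3/4}}\lesssim\|u\|_{X^\sigma},\qquad
\|(\theta_t,V_t,U_t)\|_{L^\infty H^{-1}}\lesssim\|u\|_{X^{s_0}}.
\end{equation}
If $\varphi=\psi$, the remainder in Lemma \ref{l:hol} satisfies
\begin{equation}\label{rhoN}
\big\|\lambda^{\sigma+5/2+2\epsilon}\|\rho_\lambda\|_{N_\lambda}\big\|_{\ell^2(\lambda\ge\lambda_1)}\lesssim\|u\|_{X^\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\varphi=\psi$ and put $p=q_\alpha=V-iU$, so that $p=2P_-V+2i\im P_+p$. For $Z=L^\infty$ or $Z=Y$, Lemma \ref{l:hol} gives $\|P_\lambda^+p\|_Z\lesssim\lambda^{-r}\|p\|_Z$. Summing over $\lambda>\lambda_1$ and enlarging $\lambda_1$, we obtain
\[
\|p\|_Z\lesssim1+\|p_{\le\lambda_1}\|_Z.
\]
With \eqref{rellich} this shows that $\|p\|_{L^\infty}\lesssim1$. The second bound in \eqref{Ubd} now follows from \eqref{arc}, \eqref{Ut} and \eqref{rellich}. By Lemma \ref{l:short}, it controls $p_{\le\lambda_1}$ in all our norms. Hence $\|p\|_Y\lesssim1$, and then $\|p_\mu\|_Y\lesssim\mu^{-2\epsilon}$.

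For $Z\in\{E,S,Y\}$ and $\pi_\mu=\min(1,\mu/\lambda)$, set
\[
\Sigma(Z)=\sum_\mu\pi_\mu^{2-4\epsilon}\big(\|u_\mu\|_Z+\|p_\mu\|_Z\big).
\]
We claim that
\begin{equation}\label{Sig}
\|\pa P_\lambda^+\cB(\theta,p)\|_Z\lesssim\lambda^{-1/2}\Sigma(Z),\qquad \|\pa\rho_\lambda\|_Z\lesssim\lambda^{-1-2\epsilon}\Sigma(Z).
\end{equation}
To see this, decompose all factors dyadically. Place the factor of highest frequency in $Z$ and the others in $Y$. The first bound then follows from (a)--(c).

For the second bound we use the second part of \eqref{rho}. The product of $u_{\mu_1}$, $u_{\mu_2}$ and $p_{\mu_3}$ appears with the weight
\[
(\mu_1\mu_2)^{-1/2}\pi_{\mu_1}\pi_{\mu_2}\pi_\mu,\qquad \mu=\max_j\mu_j.
\]
We have $\sum_{\mu'\le\mu}(\mu')^{-r}\pi_{\mu'}\lesssim\lambda^{-r}\pi_\mu^{1-r}$ and $\mu^{-1/2}\pi_\mu\le\lambda^{-1/2}\pi_\mu^{1/2}$. So the sum over the two lower frequencies is $\lesssim\lambda^{-1-2\epsilon}\pi_\mu^{2-4\epsilon}$, which proves \eqref{Sig}.

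By \eqref{holder} and \eqref{N1}, when $Z=S$ the right sides of \eqref{Sig} also bound the $L^2$ norms of both terms, and the second one bounds $\lambda^{1/4}\|\pa\rho_\lambda\|_{N_\lambda}$.

The norm of $X^\sigma$ gives $E,S,Y$ the weights $\lambda^\sigma,\lambda^{\sigma+1/4},\lambda^{\sigma-r}$. These exponents lie in $(0,2-4\epsilon)$. We can therefore sum in $\ell^2$ and absorb the terms in $p$, as in Lemma \ref{l:G}. This proves \eqref{Ubd} and \eqref{rhoN}.
\end{proof}

The function $\gamma$ need not decay at infinity, which is why we keep $b^\flat$ inside $\Df$. Its high frequencies gain half a derivative.

\begin{lemma}\label{l:gamma}
We have
\begin{equation}\label{gam}
\|\gamma^\sharp\|_{X^{\sigma+1/2}}+\|\gamma^\sharp\|_{L^2H^{\sigma+3/4}}\lesssim\|u\|_{X^\sigma}.
\end{equation}
Moreover, for $\mu\lesssim\lambda$ and every function $f$,
\begin{equation}\label{gam2}
\|P_\lambda(f\,\pa\gamma_\mu)\|_{N_\lambda}\lesssim\lambda^{-2\epsilon}\|f\|_{X_\lambda},
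\end{equation}
uniformly over translates of the two factors.
\end{lemma}

\begin{proof}
Since $\gamma_\alpha=U\kappa$, the bound \eqref{gam} follows from \eqref{prod}. For \eqref{gam2}, split $\kappa=\kappa_{\le\lambda}+\kappa_{>\lambda}$. By \eqref{N1}, the first part contributes at most
\[
\lambda^{-1/4}\|U\|_Y\|\kappa_{\le\lambda}\|_Y\|f\|_S\lesssim\lambda^{-2\epsilon}\|f\|_{X_\lambda}.
\]
The second part contributes at most
\[
\lambda^{-1/4}\|f\|_Y\|U\|_Y\|\kappa_{>\lambda}\|_S\lesssim\lambda^{r-s_0}\|f\|_{X_\lambda}.\qedhere
\]
\end{proof}

In particular $\|b\|_{L^\infty}\lesssim1$ and $\|b^\sharp\|_Y+\|U^\sharp\|_Y\lesssim\mu_0^{-2\epsilon}$.

\subsection{Leading terms of the time derivatives}
Let $u'=U-iH\Lambda\theta$. Each of $V,U,\Lambda\theta$ is a linear combination of $u,u'$ and their conjugates.

\begin{lemma}\label{l:time}
For $f\in\{u,u'\}$ and $\mu>\mu_0$,
\[
\|f_\mu\|_{X_\mu}+\mu^{-3/4}\|\cP f_\mu\|_{L^2}\lesssim\mu^{-s_0}.
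\]
\end{lemma}

\begin{proof}
Let $\varphi=\kappa-\frac12(U^2+V^2)$. By \eqref{arc} and \eqref{Ut},
\begin{align}
\Df\theta-U_\alpha&=(V^\flat+\gamma^\sharp)\kappa,\label{th}\\
\Df V-\kappa_\alpha&=\pa\big((V^\flat+\gamma^\sharp)V+\tfrac12U^2-\tfrac12V^2\big)-b^\flat_\alpha V-g\sin\theta,\notag\\
\Df U-|D|\kappa&=-\pa(b^\sharp U)-\tfrac12|D|(U^2+V^2)+(G-|D|)\varphi-b^\flat_\alpha U-gG\eta .\notag
\end{align}
By \eqref{prod}, the right side of \eqref{th} is bounded in $L^2H^{s_0-1/4}$. The same holds for $U_\alpha-|D|V$, by \eqref{Ubd}.

The other two right sides are bounded in $L^2H^{s_0-3/4}$. For the products we use \eqref{prod}. For $(G-|D|)\varphi$ we use Lemma \ref{l:G} with $\varrho=s_0-\frac12$. The last two terms in each line are bounded in $E$ by $C(\mu_0)$, by \eqref{rellich} in the case of $G\eta$, and so they are bounded in $L^2$ by $C(\mu_0)T^{1/2}\le1$. The commutators of $b^\flat\pa$ with $P_\mu$, $\Lambda P_\mu$ and $H\Lambda P_\mu$ are treated in the same way.
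\end{proof}

\section{The estimate for the full system}\label{s:full}

We reduce the system to a paradifferential equation for a complex unknown $w$ and estimate $w$ in $X^\sigma$. The linearized system will be reduced to the same equation, with $\sigma=0$. So we allow $\sigma\in\{0\}\cup[s_0,\frac53]$. The symbol $c_\lambda$ denotes sequences with $\|c_\lambda\|_{\ell^2}\lesssim\|w\|_{X^\sigma}$, which may change from line to line.

\subsection{The paradifferential form of the equations}

\begin{definition}
A term $R$ is \emph{negligible} if $\|P_\lambda R\|_{N_\lambda}\le o(1)\lambda^{-\sigma}c_\lambda$ for $\lambda>\lambda_0$.

A \emph{regular term} is a sum, over frequencies $(\mu,\nu;\lambda)$ with $\lmin>\lambda_0$, of boundedly many blocks of size $\lmin$. These blocks act on $(f_\mu,w_\nu)$ or $(f_\mu,\bar w_\nu)$, with $f\in\{V,U,\Lambda\theta\}$. If $\sigma>0$, we also require $\mu\lesssim\nu$.

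We write $F\equiv F'$ if, at frequencies $\lambda>\lambda_0$, the difference is a regular term plus a negligible one.
\end{definition}

In the dyadic sums below there are three regimes: $\mu\lesssim\nu\sim\lambda$, then $\mu\sim\nu\gg\lambda$, and finally $\nu\ll\mu\sim\lambda$. The last one occurs only when $\sigma=0$.

\begin{lemma}\label{l:rules}
The following terms are negligible.
\begin{enumerate}
\item Terms bounded in $L^\infty H^\sigma$ by $C(\mu_0)\|w\|_{X^\sigma}$. This covers blocks of size $\lmin$ with $\lmin\le\lambda_0$, and commutators of $b^\flat\pa$ with multipliers.
\item The terms $T_{b^\sharp}e_\alpha$ and $T_{U^\sharp}|D|e$, and regular terms with $e$ in place of $w$, provided that $\|e\|_{L^2H^{\sigma+3/4}}\lesssim\|w\|_{X^\sigma}$.
\item Sums over $\mu_0<\mu\lesssim\nu\sim\lambda$ of blocks of size $\mu$ acting on $(\gamma_\mu,w_\nu)$ or $(\gamma_\mu,\bar w_\nu)$.
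\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we gain a factor $T^{1/2}$ by \eqref{N1}. Part (3) follows from \eqref{gam2}. In (2) we have $\mu>\mu_0$, and every block has size $\lesssim\min(\lambda,\nu)$. By \eqref{N2}, the $N_\lambda$ norm of a block is
\[
\lesssim\min(\lambda,\nu)\lambda^{-1/4}\mu^{-2\epsilon}\nu^{-3/4-\sigma}c_\nu .
\]
This sums to $\mu_0^{-2\epsilon}\lambda^{-\sigma}c_\lambda$.
\end{proof}

The paradifferential equation is
\begin{equation}\label{para}
\cP w+T_{b^\sharp}w_\alpha-T_{U^\sharp}|D|\bar w\equiv0,\qquad \|P_{\le\lambda_0}w_t\|_{L^2}\le C(\mu_0)\|w\|_{X^\sigma}.
\end{equation}
Suppose that $w=w_2-i\Lambda w_1$ with $w_1,w_2$ real. Then the first relation in \eqref{para} follows from
\begin{equation}\label{pair}
\begin{aligned}
\Lambda\big(\Df w_1+T_{b^\sharp}\pa w_1+|D|T_{U^\sharp}w_1-|D|w_2\big)&\equiv0,\\
\Df w_2+T_{b^\sharp}\pa w_2-T_{U^\sharp}|D|w_2-\pa^2w_1&\equiv0 .
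\end{aligned}
\end{equation}
Indeed, commuting $\Lambda$ or $|D|$ with the paraproducts produces blocks of size $\mu$. Those which involve $V$ or $U$ are $\equiv0$ by definition, and those which involve $\gamma$ are negligible by Lemma \ref{l:rules}(3).

\begin{proposition}\label{p:red}
Let $s_0\le\sigma\le\frac53$, $\tilde V=V-U^\flat\theta_{>8\mu_0}$ and $w=\tilde V-i\Lambda\theta$. Then $\|w-u\|_{X^\sigma}\le o(1)\|u\|_{X^\sigma}$, and $w$ satisfies \eqref{para}.
\end{proposition}

\begin{proof}
By \eqref{prod},
\[
\mu_0^{1/2}\|\tilde V-V\|_{X^\sigma}+\|\tilde V-V\|_{L^2H^{\sigma+3/4}}\lesssim\|u\|_{X^\sigma}.
\]
This proves the first claim. The low frequency bound in \eqref{para} follows from \eqref{Ubd}. It remains to verify \eqref{pair} for $(w_1,w_2)=(\theta,\tilde V)$. We work at frequencies $\lambda>\lambda_0$, where $\tilde V=V-U^\flat\theta$ and $f^\flat f'=T_{f^\flat}f'$.

\emph{The equation for $\theta$.} Let $\varphi=\psi$ and $p=q_\alpha$ as in Lemma \ref{l:U}, so that $U=HV-2\im P_+p$. We expand $\Lambda\pa P_+p$ by Lemma \ref{l:hol}. The remainder is negligible by \eqref{rhoN}.

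We regard the blocks as acting on $\Lambda\theta$ and $p$. In case (a), the error blocks then have size $\lambda^{5/2}\cdot\nu\lambda^{-2}\cdot\lambda^{-1/2}=\lmin$. In case (c), the blocks have size $\lambda^{5/2}\mu^{-3/2}\lesssim\lmin$. In both cases we take $\Lambda\theta=-\im w$ as the second argument, so these terms are $\equiv0$.

For case (b), \eqref{N1} gives
\begin{equation}\label{caseb}
\|P_\lambda^+\cB_{\rm(b)}(\theta,q_\alpha)\|_{N_\lambda}
\lesssim\lambda^{-5/4}\sum_{\mu\le\lambda}\mu\|\theta_\mu\|_Y\sum_{\nu\sim\lambda}\|P_\nu^+q\|_{L^2}
\lesssim\lambda^{-3/4-2\epsilon}\sum_{\nu\sim\lambda}\|P_\nu^+q\|_{L^2}.
\end{equation}
Here $\|P_\nu^+q\|_{L^2}\lesssim\nu^{-7/4-\sigma}c_\nu$ by \eqref{Ubd}, so this part is negligible.

Only the main term in (a) remains, and it equals $\Lambda\pa(iT_pP_+\theta)$. Since $2\im(iT_pP_+\theta)=T_V\theta+T_UH\theta$, we conclude that
\[
\Lambda U_\alpha\equiv\Lambda\big(|D|V-T_V\kappa-|D|T_U\theta\big)=\Lambda\big(|D|\tilde V-T_V\kappa-|D|T_{U^\sharp}\theta\big).
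\]
We insert this in \eqref{th}. The first relation in \eqref{pair} follows once we show that
\[
\Lambda(\gamma^\sharp\kappa-T_{\gamma^\sharp}\kappa)\qquad\text{is negligible.}
\]
In this term $\gamma$ has a frequency $\mu\gtrsim\lambda$ and $\kappa$ has a frequency $\lesssim\mu$. By \eqref{gam} and \eqref{N1}, its $N_\lambda$ norm is
\[
\lesssim\lambda^{1/4}\sum_{\mu\gtrsim\lambda}\mu^{1/2-2\epsilon}\mu^{-3/4-\sigma}c_\mu\lesssim\lambda^{-\sigma-2\epsilon}c_\lambda .
\]

\emph{The equation for $\tilde V$.} By \eqref{mat} and \eqref{th},
\[
\Df(V-U^\flat\theta)=\kappa_\alpha-b^\sharp V_\alpha+U^\sharp U_\alpha+(U^\sharp V+U^\flat b^\sharp)\kappa-\theta\Df U^\flat-g\sin\theta .
\]
The last two terms are covered by Lemma \ref{l:rules}(1).

In the cubic term, let $\nu\gtrsim\lambda$ be the highest frequency. Place that factor in $S$ and the other two in $Y$. If the highest frequency belongs to $\kappa$, we gain $\mu_0^{-2\epsilon}$ from the factor $U^\sharp$ or $b^\sharp$. Otherwise we use $\|\kappa_{\le\nu}\|_Y\lesssim\nu^{1/2-2\epsilon}$. In both cases the $N_\lambda$ norm is $\lesssim\mu_0^{-2\epsilon}\lambda^{-1/4}\nu^{1/4-\sigma}c_\nu$, so the cubic term is negligible.

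The term $\gamma^\sharp V_\alpha-T_{\gamma^\sharp}V_\alpha$ is negligible as well. As above, its $N_\lambda$ norm is $\lesssim\lambda^{-1/4}\sum_{\mu\gtrsim\lambda}\mu^{1-2\epsilon}\mu^{-3/4-\sigma}c_\mu$.

Finally, for $f\in\{U,V\}$ we have at these frequencies
\[
f^\sharp f_\alpha=T_{f^\sharp}f_\alpha+T_{f_\alpha}f+\tfrac12\pa\Pi(f,f),
\]
and the last two terms consist of blocks of size $\lmin$. By Lemma \ref{l:rules}(2) and \eqref{Ubd}, we may replace $V$ by $\tilde V$ and $U$ by $H\tilde V$ in the factor of higher frequency. This gives the second relation in \eqref{pair}.
\end{proof}

\subsection{The normal form transformation}
For $\lambda>\lambda_0$, define
\[
L_\lambda=\partial_t+\beta\pa+\tfrac12\beta_\alpha+i|D|^{3/2},\qquad\beta=b_{\le\delta\lambda}.
\]
Write $P_\lambda=\sum_JP_J$, where the $O(1/\delta)$ multipliers $P_J$ are smooth bumps on intervals $J$ of length at most $\delta\lambda$.

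\begin{proposition}\label{p:nf}
Suppose that $w$ is smooth and satisfies \eqref{para}. Then there are smooth functions $B_J$ such that $w_J=P_Jw+B_J$ has Fourier support within distance $2\delta\lambda$ of $J$, and
\[
\|B_J\|_{X_\lambda}\lesssim\lambda^{-1/2-\sigma}c_\lambda,\qquad\|L_\lambda w_J\|_{N_\lambda}\le o(1)\lambda^{-\sigma}c_\lambda .
\]
\end{proposition}

\begin{proof}
We estimate the paraproducts and the regular term in \eqref{para} by \eqref{prod}, and we use $\|R\|_{L^2}\le\nu^{1/2}\|R\|_{N_\nu}$ for the negligible term. This gives
\begin{equation}\label{Pw}
\|\cP w_\nu\|_{L^2}\lesssim\nu^{3/4-\sigma}c_\nu,\qquad\nu>\lambda_0 .
\end{equation}

Now apply $P_J$ to \eqref{para}. The terms $P_JT_{b^\sharp}w_\alpha-\beta^\sharp\pa P_Jw$ and $\beta^\sharp_\alpha P_Jw$ consist of blocks of size $\mu$ acting on $(b_\mu,w_\nu)$. So Lemma \ref{l:rules} gives
\[
L_\lambda P_Jw=P_JT_{U^\sharp}|D|\bar w+Q+R .
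\]
Here $Q$ is regular and supported in frequency within $2\delta\lambda$ of $J$, and $\|R\|_{N_\lambda}\le o(1)\lambda^{-\sigma}c_\lambda$. The blocks of the first term with $\nu\le\lambda_0$ can be put in $R$.

We express the first argument of each remaining block through $u,u'$ and their conjugates. Each argument then solves an equation for $\cP_\iota=\Df+i\iota|D|^{3/2}$, with a sign $\iota=\pm1$, and Lemma \ref{l:time} and \eqref{Pw} apply. The resonance function of the block is
\[
\Omega=|\xi_1+\xi_2|^{3/2}-\iota_1|\xi_1|^{3/2}-\iota_2|\xi_2|^{3/2}.
\]
For $x,y>0$ we have $(x+y)^{3/2}-x^{3/2}-y^{3/2}\sim\min(x,y)\max(x,y)^{1/2}$. Hence $|\Omega|\gtrsim\lmin\lmax^{1/2}$, and $1/\Omega$ obeys the corresponding symbol bounds. For the blocks of $T_{U^\sharp}|D|\bar w$, which have size $\lambda$, we have $\iota_2=-1$ and $\Omega\sim\lambda^{3/2}$.

In both cases, dividing the symbol by $-i\Omega$ produces a block $B$ of size $\lmax^{-1/2}$. Let $B_J$ be the sum of these blocks. By \eqref{prod},
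\begin{equation}\label{BJ}
\|B_J\|_{X_\lambda}+\lambda^{1/4}\|B_J\|_{L^2}\lesssim\lambda^{-1/2-\sigma}c_\lambda .
\end{equation}
The main term of $\cP B$ cancels the given block. Three kinds of errors remain in $L_\lambda w_J$. We suppress complex conjugates when writing them.

\emph{(i) The equations for the two arguments.} By \eqref{N2},
\begin{multline*}
\|B(\cP_{\iota_1}f_\mu,w_\nu)\|_{N_\lambda}+\|B(f_\mu,\cP_{\iota_2}w_\nu)\|_{N_\lambda}\\
\lesssim\lmax^{-1/2}\lambda^{-1/4}\big(\min(\lambda,\nu)^r\mu^{3/4}+\min(\lambda,\mu)^r\nu^{3/4}\big)\mu^{-s_0}\nu^{-\sigma}c_\nu .
\end{multline*}
In the three regimes, this is bounded respectively by
\[
\mu^{-2\epsilon}\lambda^{-\sigma}c_\nu,\qquad\lambda^{r-1/4}\nu^{1/4-s_0-\sigma}c_\nu,\qquad\lambda^{-2\epsilon}(\nu/\lambda)^rc_\nu .
\]
Since $\mu>\mu_0$, the sum is $\lesssim\mu_0^{-2\epsilon}\lambda^{-\sigma}c_\lambda$.

\emph{(ii) The Leibniz error for $b^\flat\pa$.} This is
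\[
b^\flat\pa B(f_\mu,w_\nu)-B(b^\flat\pa f_\mu,w_\nu)-B(f_\mu,b^\flat\pa w_\nu).
\]
It has frequency $\lesssim\lambda$. By \eqref{kernel} and the mean value theorem, it is bounded by an integral of products of translates of $f_\mu$ and $w_\nu$, with total mass $C(\mu_0)\lmax^{1/2}\lambda^{-1}$. Bernstein's inequality bounds its $E$ norm by
\[
C(\mu_0)\lmax^{1/2}\lambda^{-1}\lmin^{1/2}\mu^{-s_0}\nu^{-\sigma}c_\nu .
\]
This sums to $C(\mu_0)\lambda^{-\sigma}c_\lambda$, and we gain $T^{1/2}$ in $N_\lambda$.

\emph{(iii) The difference $L_\lambda-\cP$.} By \eqref{N1} and \eqref{BJ},
\[
\|\beta^\sharp\pa B_J+\tfrac12\beta^\sharp_\alpha B_J\|_{N_\lambda}\lesssim\mu_0^{-2\epsilon}\lambda^{3/4}\|B_J\|_{L^2}\lesssim\mu_0^{-2\epsilon}\lambda^{-\sigma}c_\lambda .
\]
The term $b^\flat_\alpha B_J$ is covered by Lemma \ref{l:rules}(1).
\end{proof}

This result also describes the structure of the advection velocity.

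\begin{lemma}\label{l:b}
For $\mu>\lambda_0$, the function $b_\mu$ is the sum of boundedly many $(0,4\mu^{1/2})$-waves of size $\lesssim\mu^{-1/2}$ and of a function whose $Y$ norm is $\lesssim\mu^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Propositions \ref{p:red} and \ref{p:nf} with $\sigma=s_0$, at frequency $\mu$. Then
\[
b_\mu=\sum_J\re w_J-\sum_J\re B_J+P_\mu(U^\flat\theta)-\gamma_\mu .
\]
By Lemma \ref{l:flux}, $w_J$ and $\bar w_J$ are $(0,4\mu^{1/2})$-waves of size $\lesssim\mu^{-s_0}$. The other terms have $Y$ norm $\lesssim\mu^{r-s_0-1/2}$.
\end{proof}

\subsection{The estimate for the paradifferential flow}

\begin{proposition}\label{p:flow}
Let $\lambda>\lambda_0$. Let $v$ be smooth, with Fourier support in an interval of length $5\delta\lambda$ on which $|\xi|\sim\lambda$. Then
\[
\|v\|_{X_\lambda}\le C_0\big(\|v(0)\|_{L^2_\alpha}+\|L_\lambda v\|_{N_\lambda}\big).
\]
\end{proposition}

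\begin{proof}
Put $F=L_\lambda v$ and
\[
A=\|v\|_{X_\lambda}+\|F\|_{N_\lambda},\qquad e^2=\|v(0)\|_{L^2_\alpha}^2+\|v\|_{X_\lambda}\|F\|_{N_\lambda}.
\]

\emph{Step 1: transversal bounds.} By Lemma \ref{l:flux}, $v$ is a $(c,d)$-wave of size $C_0e$, with $|c|\sim\lambda^{1/2}$ and $d\le C\delta\lambda^{1/2}$ for an absolute constant $C$. By Lemma \ref{l:trans},
\begin{equation}\label{bil}
\|vv'\|_{L^2}\le C_0\lambda^{-1/4}e
\end{equation}
for every $(0,4\mu^{1/2})$-wave $v'$ of size one with $\mu\le\delta\lambda$.

For $v'\in\mathcal W_\mu$ with $\mu>\delta\lambda$, we use H\"older's inequality in $L^4$ instead. We also observe that $v$, divided by $C_0(e+\lambda^{-1/8-\epsilon}\|v\|_{L^4})$, belongs to $\mathcal W_\mu$ for some $\mu\sim\lambda$. This controls the $Y$ norm. Altogether,
\begin{equation}\label{step1}
\|v\|_{X_\lambda}\le C_0\big(e+\lambda^{-1/8-\epsilon}\|v\|_{L^4}\big).
\end{equation}
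It is therefore enough to prove
\begin{equation}\label{L4}
\|v\|_{L^4}\lesssim\lambda^{1/8+\epsilon/4}A .
\end{equation}
Indeed, the last term of \eqref{step1} is then $o(1)A$, and the proposition follows by absorption.

\emph{Step 2: finer frequency localization.} By Lemma \ref{l:b}, \eqref{bil} and \eqref{holder}, for $\lambda_0<\mu\le\delta\lambda$,
\[
\sup_h\|b_\mu(\cdot+h)\,v\|_{L^2}\lesssim\mu^{-1/2}\lambda^{-1/4}A .
\]
For the lower frequencies of $b$ we use $T^{1/2}\|\pa b_{\le\lambda_0}\|_{L^\infty}\le1$. Summing over $\mu$, we get
\begin{equation}\label{db}
\|(\Delta_h\beta)v_\alpha\|_{L^2}\lesssim\big(\lambda^{3/4}|h|^{1/2}+\lambda|h|\big)A,\qquad\|\beta_\alpha v\|_{L^2}\lesssim\lambda^{1/4}A,
\end{equation}
uniformly over translates of the factors.

Fix a dyadic $\nu$ with $\lambda^{1/2+\epsilon}<\nu\lesssim\lambda$, and let $\ell=\delta\nu$. Write $v=\sum_kv_k$, where $v_k=\omega(D/\ell-k)v$ and the integer translates of $\omega\in C_c^\infty(-1,1)$ form a partition of unity. Bessel's inequality for Fourier series gives, for any function $\Gamma$,
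\[
\sum_k\Big|\int e^{ik\ell h}\ell\check\omega(\ell h)\Gamma(h)\,dh\Big|^2\lesssim\int\ell\langle\ell h\rangle^{-10}|\Gamma(h)|^2dh .
\]
We apply this pointwise to the commutators of $\omega(D/\ell-k)$ with $\beta\pa$ and with $\beta_\alpha$. Since $\ell\ge\lambda^{1/2}$ and $\|F\|_{L^2}\le\lambda^{1/2}A$, the bound \eqref{db} yields
\[
\sum_k\|L_\lambda v_k\|_{L^2}^2\lesssim\lambda A^2 .
\]

\emph{Step 3: subdivision of time.} By Step 2, we can cut $[0,T]$ into $O(\lambda^{1/2})$ intervals $I$ such that
\[
\int_I\Big(\sum_k\|L_\lambda v_k(t)\|_{L^2_\alpha}^2\Big)^{1/2}dt\le A .
\]
By Lemma \ref{l:flux}, the restriction of $v_k$ to $I$ is a wave with velocity $\frac32\sgn(k)|k\ell|^{1/2}$. Its spread is at most $C\delta\nu\lambda^{-1/2}$, because $\nu\lambda^{-1/2}>\lambda^\epsilon$ and $\|\beta\|_{L^\infty}\lesssim1$. By Minkowski's inequality, the sizes $e_k$ of these waves satisfy $\sum_ke_k^2\lesssim A^2$.

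Only pairs $v_k\bar v_{k'}$ with $|k-k'|\sim1/\delta$ contribute to $P_\nu|v|^2$. Their velocities differ by an amount comparable to $\nu\lambda^{-1/2}$. Lemma \ref{l:trans} gives
\[
\|P_\nu|v|^2\|_{L^2(I\times\R)}\lesssim\lambda^{1/4}\nu^{-1/2}A^2.
\]
Summing the squares over $I$, we obtain $\|P_\nu|v|^2\|_{L^2}\lesssim\lambda^{1/2}\nu^{-1/2}A^2$.

For the remaining frequencies, Bernstein's inequality gives $\|P_{\le\lambda^{1/2+\epsilon}}|v|^2\|_{L^2}\lesssim\lambda^{1/4+\epsilon/2}A^2$. Adding these bounds proves \eqref{L4}.
\end{proof}

\subsection{Proof of Theorem \ref{t:est}(1)}
Let $w$ be a smooth function satisfying \eqref{para}. Propositions \ref{p:nf} and \ref{p:flow} control its frequencies $\lambda>\lambda_0$, and Lemma \ref{l:short} controls the others. Thus $\|w\|_{X^\sigma}\le C_0\|w(0)\|_{H^\sigma}+o(1)\|w\|_{X^\sigma}$. After absorbing the last term,
\begin{equation}\label{main}
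\|w\|_{X^\sigma}\le C_0\|w(0)\|_{H^\sigma}.
\end{equation}
By Proposition \ref{p:red}, it follows that
\begin{equation}\label{mainu}
\|u\|_{X^\sigma}\le C_0\|u(0)\|_{H^\sigma},\qquad s_0\le\sigma\le\tfrac53 .
\end{equation}

We now compare this with the Eulerian norms. The maps $x\mapsto\alpha$ and $\alpha\mapsto x$ are bi-Lipschitz, and their second derivatives are in $L^2$. Composition with them is therefore bounded on $H^\varrho$ for $0\le\varrho\le2$. Apply this to $\theta$, $\kappa$ and $V$, and use
\[
\eta_x=\tan\theta,\qquad\kappa=\partial_x\sin\theta,\qquad\psi_x=V/\cos\theta .
\]
The Moser estimates give $\|u\|_{H^\sigma}\approx\|\partial_x\bu\|_{\cH^\sigma}$. The constants depend only on a bound for $\|\partial_x\bu\|_{\cH^{s_0}}$, or equivalently on bounds for $\|u\|_{H^{s_0}}$ and the slope.

It remains to justify \eqref{boot}. In terms of $M_0$, we have $\|u(0)\|_{H^{s_0}}\le K$ and $|\theta(0)|\le\theta_1<\pi/2$. Choose $\theta_*\in(\theta_1,\pi/2)$ and let $M$ be a large multiple of $C_0K$.

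Under \eqref{boot}, the bound \eqref{mainu} improves the first assumption. Interpolating \eqref{Ubd} with the $H^1$ bound for $\theta$ gives $\|\theta(t)-\theta(0)\|_{L^\infty}\lesssim t^{1/4}$, which improves the second. The $X^{s_0}$ norm is subadditive in the time interval. By Lemma \ref{l:short} and smoothness, on intervals shrinking to a time $t$ its upper limit is at most $C_0\|u(t)\|_{H^{s_0}}$. A continuity argument now establishes \eqref{boot} up to a time $T$ which depends only on $g,s_0,M_0$. \qed

\section{The estimate for the linearized system}\label{s:lin}

In this section $\sigma=0$. Given a smooth solution $(n,\varphi)$ of \eqref{lin}, set
\[
\tilde\varphi=\varphi+U^\sharp n,\qquad w=\tilde\varphi-i\Lambda n .
\]
The changes of variable and the multipliers involved are bounded on $H^{1/2}$ and on $L^2$. So $\|w(t)\|_{L^2_\alpha}\approx\|\dot\bu(t)\|_{\cH^0}$. By \eqref{main}, Theorem \ref{t:est}(2) follows from the next result.

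\begin{proposition}
The function $w$ satisfies \eqref{para} with $\sigma=0$.
\end{proposition}

\begin{proof}
Normalize $\|w\|_{X^0}=1$. By \eqref{prod},
\begin{equation}\label{nb}
\|U^\sharp n\|_{X^{1/2}}+\|U^\sharp n\|_{L^2H^{3/4}}\lesssim1,\qquad\|n_{\le\nu}\|_Y\lesssim\nu^{2\epsilon}.
\end{equation}
In particular $\|\varphi\|_{X^0}\lesssim1$. Let
\[
\mathcal E=G\varphi-|D|\tilde\varphi .
\]
By \eqref{nb} and Lemma \ref{l:G}, we have $\|\mathcal E\|_{L^2H^{-1/4}}\lesssim1$. Using \eqref{mat} and $b_\alpha=V_\alpha-U\kappa$, we rewrite \eqref{lin} as
\begin{align}
\Df n&=|D|\tilde\varphi-\pa(b^\sharp n)-|D|(U^\sharp n)+(G-|D|)\varphi-b^\flat_\alpha n,\label{l1}\\
\Df\tilde\varphi&=n_{\alpha\alpha}-b^\sharp\tilde\varphi_\alpha+U^\sharp|D|\tilde\varphi+U^\sharp\mathcal E+\mathfrak c\,n-(g\cos\theta+D_tU^\flat)n,\label{l2}
\end{align}
where
\[
\mathfrak c=\kappa^2-VU_\alpha-U^\sharp V_\alpha+(UU^\sharp-V^2)\kappa .
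\]
We verify \eqref{pair} for $(w_1,w_2)=(n,\tilde\varphi)$. The last term in each of \eqref{l1} and \eqref{l2} is covered by Lemma \ref{l:rules}(1).

\emph{Step 1: $\Lambda(G-|D|)\varphi\equiv0$.} By \eqref{qid}, we must expand $\Lambda\pa P_+q$, and we use Lemma \ref{l:hol}. The first bound in \eqref{rho} and Lemma \ref{l:G} give
\[
\lambda^{3/2}\|\rho_\lambda\|_{N_\lambda}\lesssim\lambda^{3/2}\lambda^{-1/4}\lambda^{-2r}\lambda^{-1/4}c_\lambda=\lambda^{-4\epsilon}c_\lambda .
\]
Case (b) is negligible by \eqref{caseb}, since now $\|P_\nu^+q\|_{L^2}\lesssim\nu^{-3/4}c_\nu$.

We regard the other blocks as acting on $(\Lambda\theta,q)$. They have size $\nu$ in case (a), including the main term, and size $\lambda^{3/2}\mu^{-1/2}$ in case (c). Both sizes are $\lesssim\lmin$. The blocks with $\lmin\le\lambda_0$ are negligible by \eqref{rellich}. In the others we may replace $q$ by $2P_-\tilde\varphi$, by Lemma \ref{l:G}, \eqref{nb} and Lemma \ref{l:rules}(2). What remains is regular.

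\emph{Step 2: the transport terms.} Consider the second and third terms on the right of \eqref{l1} and \eqref{l2}. Their paraproduct parts, in which $b^\sharp$ or $U^\sharp$ has the lower frequency, are the terms displayed in \eqref{pair}. The only extra term is $\Lambda T_{b^\sharp_\alpha}n$, which is $\equiv0$.

In the remaining interactions, the coefficient has frequency $\mu\gtrsim\lambda$, and $n$ or $\tilde\varphi$ has frequency $\nu\lesssim\mu$. There we may replace $b^\sharp$ by $V^\sharp$ and $U^\sharp$ by $HV^\sharp$. Indeed, the differences have $L^2$ norm $\lesssim\mu^{-3/4-s_0}$ at frequency $\mu$, by \eqref{Ubd} and \eqref{gam}. By \eqref{N1} and \eqref{N2}, the resulting errors in the two equations have $N_\lambda$ norm
\[
\lesssim\sum_{\mu\gtrsim\lambda}\big(\lambda^{5/4}\mu^{2\epsilon}+\lambda^{r-1/4}\mu\big)\mu^{-3/4-s_0}\lesssim\lambda^{-2\epsilon}.
\]
After this replacement, the bilinear forms in $(V^\sharp,n)$ and in $(V^\sharp,\tilde\varphi)$ have the symbols
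\[
-i(\xi_1+\xi_2)\big(1-\sgn(\xi_1+\xi_2)\sgn\xi_1\big),\qquad-i\xi_2\big(1+\sgn\xi_1\sgn\xi_2\big).
\]
The first symbol vanishes unless $|\xi_2|>|\xi_1|$, which forces $\mu\sim\nu\gtrsim\lambda$. After applying $\Lambda$ and using $\Lambda n$ as the argument, its blocks have size $\lambda^{3/2}\nu^{-1/2}\lesssim\lmin$. The second symbol vanishes unless $\xi_1\xi_2>0$, which forces $\lambda\sim\mu$. Its blocks have size $\nu\sim\lmin$. So both forms are $\equiv0$.

\emph{Step 3: $U^\sharp\mathcal E$ is negligible.} By \eqref{N2},
\[
\|P_\lambda(U_\mu\mathcal E_\nu)\|_{N_\lambda}\lesssim\lambda^{-1/4}\min(\lambda,\mu)^r\mu^{-s_0}\nu^{1/4}c_\nu .
\]
The sum over $\mu>\mu_0$ and $\nu$ is $\lesssim\mu_0^{-2\epsilon}c_\lambda$ in each of the three regimes.

\emph{Step 4: $\mathfrak c\,n$ is negligible.} The cubic part of $\mathfrak c$ is bounded in $L^2$. The quadratic part is a sum of terms $ff'$, whose factors have frequencies $\nu\ge\nu'$ and satisfy $\|f\|_{X_\nu}\|f'\|_{X_{\nu'}}\lesssim\nu^{1-s_0}(\nu')^{-s_0}$.

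Fix $\lambda$. Let $\mathfrak c''$ collect the terms with $\nu\sim\nu'\gg\lambda$, and let $\mathfrak c'=\mathfrak c-\mathfrak c''$. By \eqref{prod},
\[
\|\mathfrak c'_{\le\mu}\|_{L^2}\lesssim\mu^{3/4-s_0}\qquad\text{for }\mu\gtrsim\lambda.
\]
We treat the frequencies $\lesssim\lambda$ of $n$ by \eqref{N1} and the higher ones by \eqref{N2}. This gives
\[
\|P_\lambda(\mathfrak c'n)\|_{N_\lambda}\lesssim\lambda^{-1/4}\lambda^{2\epsilon}\lambda^{3/4-s_0}+\lambda^{r-1/4}\sum_{\mu\gg\lambda}\mu^{-1/2}\mu^{3/4-s_0}\lesssim\lambda^{-2\epsilon}.
\]
In $P_\lambda(\mathfrak c''n)$, only the frequencies $\lesssim\nu$ of $n$ contribute. We put $f'n_{\lesssim\nu}$ in $L^2$ and apply \eqref{N2} with the factor $f$. This gives
\[
\|P_\lambda(\mathfrak c''n)\|_{N_\lambda}\lesssim\lambda^{r-1/4}\sum_{\nu\gg\lambda}\nu^{1-2s_0}\nu^{-1/4}\nu^{2\epsilon}\lesssim\lambda^{-4\epsilon}.
\]
This completes the proof of \eqref{pair}.

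\emph{Step 5: low frequencies.} By \eqref{lin} and \eqref{rellich}, $\|n_t\|_{L^\infty H^{-1}}\lesssim1$. The bounds for \eqref{l2} in Steps 2--4 also hold for $\lambda\le\lambda_0$, without a small factor. For such $\lambda$, the paraproducts and the second bilinear form in Step 2 involve only bounded frequencies. Hence $\|P_{\le\lambda_0}\tilde\varphi_t\|_{L^2}\le C(\mu_0)$.
\end{proof}

\section{The proof of local well-posedness}\label{s:lwp}

We use the following results on regular solutions. They do not depend on the positivity of $g$, since $g\eta$ is a bounded term.
\begin{itemize}
\item Smooth data generate a unique maximal smooth solution \cite{ABZ1,PN1}.
\item While a smooth solution is bounded in $\cH^{8/3}$, its higher norms are controlled by this bound and by the data, and it can be continued \cite{PN1}.
\item For large $k$, solutions which are bounded in $\cH^{k+3/2}$ depend on their data in a Lipschitz way in $\cH^k$ \cite{ABZ1,PN1}.
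\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:lwp}]
\textbf{(1) Smooth solutions.} By \eqref{ww}, \eqref{rellich} and Theorem \ref{t:est}(1),
\[
\|\eta_t\|_{L^2_x}+\|\psi_t+g\eta\|_{L^2_x}\lesssim\|\partial_x\bu_0\|_{\cH^{s_0}}.
\]
Together with Theorem \ref{t:est}(1), this gives
\begin{equation}\label{hi}
\|\bu(t)\|_{\cH^{8/3}}\lesssim\|\bu_0\|_{\cH^{8/3}},\qquad t\le T.
\end{equation}
So the solution remains smooth on $[0,T]$.

Now join two smooth data by a segment $\bu_0^\tau$, $0\le\tau\le1$. The segment stays in the admissible set, which is convex. The map $\tau\mapsto\bu^\tau$ is Lipschitz with values in $H^m([0,T];\cH^k)$ for all $m$ and $k$. Hence it is differentiable for almost every $\tau$, and its derivative is a smooth solution of the linearized system. Integrating Theorem \ref{t:est}(2) in $\tau$ gives \eqref{lip} for smooth data.

\textbf{(2) Rough solutions.} We use frequency envelopes as in \cite{IT3}. Let $\bu^\lambda$ be the solution with data $P_{\le\lambda}\bu_0$, and let
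\[
d_\lambda=\sum_\mu\min(\lambda/\mu,\mu/\lambda)^{1/10}\|P_\mu\bu_0\|_{\cH^{s+1}},\qquad\|d_\lambda\|_{\ell^2}\lesssim\|\bu_0\|_{\cH^{s+1}}.
\]
By \eqref{hi} and \eqref{lip}, uniformly on $[0,T]$,
\[
\|\bu^\lambda\|_{\cH^{8/3}}\lesssim\lambda^{5/3-s}d_\lambda,\qquad\|\bu^{2\lambda}-\bu^\lambda\|_{\cH^0}\lesssim\lambda^{-s-1}d_\lambda .
\]
Therefore $\|P_\mu(\bu^{2\lambda}-\bu^\lambda)\|_{\cH^{s+1}}\lesssim\min(\lambda/\mu,\mu/\lambda)^{1/6}d_\lambda$. It follows that $\bu^\lambda$ converges in $C([0,T];\cH^{s+1})$ to a limit $\bu$, with
\begin{equation}\label{tail}
\sup_{[0,T]}\|\bu-\bu^\lambda\|_{\cH^{s+1}}\lesssim\Big(\sum_{\mu\ge\lambda}d_\mu^2\Big)^{1/2}.
\end{equation}
The map $(\eta,\psi)\mapsto G(\eta)\psi$ is continuous from $\cH^{s+1}$ to $L^2$ for $s>\frac12$ \cite{ABZ2}. So $\bu$ solves \eqref{ww}. The bound \eqref{lip} passes to the limit. It also shows that $\bu$ is the classical solution when $\bu_0$ is smooth.

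\textbf{(3) Continuous dependence.} Suppose that $\bu_{0,j}\to\bu_0$ in $\cH^{s+1}$. The envelopes then converge in $\ell^2$, so the right side of \eqref{tail} tends to zero uniformly in $j$. For fixed $\lambda$, interpolation between \eqref{lip} and \eqref{hi} gives $\bu_j^\lambda\to\bu^\lambda$ in $C([0,T];\cH^{s+1})$. Hence $\bu_j\to\bu$ in this space. In particular, $\bu$ is the limit of every sequence of smooth solutions whose admissible data converge to $\bu_0$.
\end{proof}

\section{Failure of the Lipschitz bound below \texorpdfstring{$3/8$}{3/8}}\label{s:fail}

We use the phase decoherence argument known for the cubic Schr\"odinger equation \cite{CCT}. The Lipschitz bound that we wish to contradict supplies the stability needed to compare true and approximate solutions.

\begin{proof}[Proof of Theorem \ref{t:fail}]
Suppose that $T,M_0,C$ exist. Choose $0<\vartheta<\frac15$ with $s(\frac43+\vartheta)<\frac12(1-\vartheta)$. For small $\varepsilon>0$, let
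\[
L=\varepsilon^{-1-\vartheta},\qquad\lambda=\varepsilon^{-4/3-\vartheta}.
\]

\textbf{(1) Approximate solutions.} The Taylor expansion of $G(\eta)$ begins with the terms \cite{CS}
\[
|D|,\qquad D\eta D-|D|\eta|D|,\qquad-\tfrac12\big(D^2\eta^2|D|+|D|\eta^2D^2-2|D|\eta|D|\eta|D|\big).
\]
For a complex function $\zeta$, put
\[
\mathbf v=\Big(\re\big(\zeta-\tfrac14\zeta^2+\tfrac1{16}\zeta^3\big),\ \im\big(|D|^{1/2}\zeta-\tfrac14\zeta^2+\tfrac1{16}\zeta^3-\tfrac1{16}|\zeta|^2\zeta\big)\Big).
\]
Let $\zeta=Ae^{i(x-t+|A|^2t/16)}$ with $A$ constant. Substitution shows that $\mathbf v$ solves \eqref{ww} with $g=0$ up to an error $O(|A|^4)$. This is the expansion of Crapper's wave \cite{Cr}.

We modulate this wave. For a real $f\in C_c^\infty(\R)$ and $K\ge1$, take
\[
\zeta=\varepsilon f(X)\exp\big(i(x-t)+\tfrac i{16}\varepsilon^2f(X)^2t\big),\qquad X=\frac{x-\frac32t}{L},\qquad0\le t\le K\varepsilon^{-2}.
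\]
Then $\|\mathbf v\|_{\cH^k}\le C_{k,K}\varepsilon L^{1/2}$ for all $k$. We claim that the residual $\mathbf r$ of $\mathbf v$ in \eqref{ww}, with gravity $g\lambda^{-2}$, satisfies
\begin{equation}\label{res}
\|\mathbf r\|_{\cH^0}\le C_KL^{1/2}\big(\varepsilon L^{-2}+\varepsilon^2L^{-1}+\varepsilon^4+\varepsilon\lambda^{-2}\big)\le C_K\varepsilon^{3+\vartheta}L^{1/2}.
\end{equation}

The first term arises from $\zeta_t+i|D|^{3/2}\zeta-\frac i{16}|\zeta|^2\zeta$, by expanding $|\xi|^{3/2}$ at $\xi=1$. The last term comes from gravity.

The quadratic and cubic terms of \eqref{ww} are built from products, $\partial_x$ and $|D|$. These symbols are Lipschitz. So we may treat the amplitude of each harmonic as constant, at a relative cost $O(L^{-1})$. This gives the second term, and it reduces the main part to the computation for constant $A$.

Each higher Taylor term is also built from products, $\partial_x$ and $|D|$. We put one factor in $H^k$ and the others in the weighted Wiener algebra with norm $\|\langle\xi\rangle^k\hat f\|_{L^1}$. Each such term is then $O(\varepsilon^4L^{1/2})$. Finally, by iterating the shape derivative formula, the Taylor remainder of order ten is $O(\|\mathbf v\|_{\cH^k}^{10})=O(\varepsilon^4)$ for large $k$. This proves \eqref{res}.

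\textbf{(2) Comparison with true solutions.} Let $\mathbf v^\lambda$ be the rescaling of $\mathbf v$ by \eqref{scaling}. It is an approximate solution with gravity $g$. For fixed $K$ and $\varepsilon\to0$,
\[
\|\mathbf v^\lambda\|_{\cH^{s+1}}\le C_K\lambda^s\varepsilon L^{1/2}\to0,\qquad t_*:=K\varepsilon^{-2}\lambda^{-3/2}\to0 .
\]
Let $\Phi_t$ be the flow, let $t_j=jt_*/N$, and write
\[
\Phi_{t_*}\mathbf v^\lambda(0)-\mathbf v^\lambda(t_*)=\sum_{j<N}\Big(\Phi_{t_*-t_{j+1}}\Phi_{t_*/N}\mathbf v^\lambda(t_j)-\Phi_{t_*-t_{j+1}}\mathbf v^\lambda(t_{j+1})\Big).
\]
For large $N$, the classical local theory shows that $\Phi_{t_*/N}\mathbf v^\lambda(t_j)$ lies in the ball of radius $M_0$. It also shows that this point differs from $\mathbf v^\lambda(t_{j+1})$ by $-t_*/N$ times the residual, plus $O(N^{-2})$. We apply \eqref{lip} to each term and let $N\to\infty$.

Rescaling multiplies the $L^2$ norm of the second component by $\lambda^{-1}$, and it multiplies the $\cH^0$ norm by at most $\lambda^{-1}$. So \eqref{res} gives
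\begin{equation}\label{cmp}
\|\Phi_{t_*}\mathbf v^\lambda(0)-\mathbf v^\lambda(t_*)\|_{\cH^0}\le C_K\varepsilon^\vartheta\cdot\lambda^{-1}\varepsilon L^{1/2}.
\end{equation}

\textbf{(3) Decoherence.} Use the two profiles $f_1=f\neq0$ and $f_2=(1+1/K)f$. The corresponding data differ in $\cH^0$ by at most $C_fK^{-1}\lambda^{-1}\varepsilon L^{1/2}$. Apply \eqref{lip} and \eqref{cmp} to the second components at time $t_*$, divide by $\lambda^{-1}\varepsilon L^{1/2}$, and let $\varepsilon\to0$. We obtain
\[
\big\|f_1e^{iKf_1^2/16}-f_2e^{iKf_2^2/16}\big\|_{L^2}\le\sqrt2\,CC_fK^{-1}.
\]
As $K\to\infty$, the left side tends to $\|f(e^{if^2/8}-1)\|_{L^2}>0$. This is a contradiction.
\end{proof}

\appendix

\section{Function spaces and multilinear estimates}\label{s:app}

The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. We use a standard inhomogeneous Littlewood-Paley decomposition $f=\sum f_\lambda$, $f_\lambda=P_\lambda f$, with even symbols and $0\le P_{\le\lambda}\le1$. The projections $P_\pm$ select positive and negative frequencies, $P_\lambda^+=P_\lambda P_+$, and $H=-i\sgn D$. The paraproducts are
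\[
T_ff'=\sum_{\lambda\ge1/\delta}f_{\le\delta\lambda}f'_\lambda,\qquad\Pi(f,f')=ff'-T_ff'-T_{f'}f.
\]
Norms $L^p$ without a subscript are taken in space-time, and $E=L^\infty_tL^2_\alpha$. Functions on a time interval are extended by zero. As before, $r=\frac12+2\epsilon$. The constants in this appendix depend at most on $\epsilon$.

\subsection{Waves and transversality}

\begin{definition}
A smooth function $v$ on $I\times\R$, with $I$ a compact interval, is a \emph{$(c,d)$-wave of size $e$} if $\partial_t|v|^2+\pa j=\Sigma$, where
\[
\big|j-c|v|^2\big|\le d\int|v(t,\alpha+h)|^2\,d\mathfrak p(h),\qquad\|v\|_E^2+\|\Sigma\|_{L^1}\le e^2
\]
for some probability measure $\mathfrak p$. We call $c$ the velocity and $d$ the spread.
\end{definition}

The next lemma is a form of the interaction Morawetz, or div-curl, estimate; compare \cite{IT2,SZ}.

\begin{lemma}\label{l:trans}
For $i=1,2$, let $v_i$ be a $(c_i,d_i)$-wave of size $e_i$. If $|c_1-c_2|>2(d_1+d_2)$, then
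\[
\|v_1v_2\|_{L^2}\lesssim|c_1-c_2|^{-1/2}e_1e_2 .
\]
\end{lemma}

\begin{proof}
On the common time interval, differentiate $\iint_{\alpha<\alpha'}|v_1(\alpha)|^2|v_2(\alpha')|^2\,d\alpha\,d\alpha'$ in $t$. This gives
\[
\Big|\iint\big(j_1|v_2|^2-j_2|v_1|^2\big)\,d\alpha\,dt\Big|\lesssim e_1^2e_2^2 .
\]
The same holds for all translates of $v_1$. Hence the finite quantity $B=\sup_h\|v_1(\cdot+h)v_2\|_{L^2}^2$ satisfies $|c_1-c_2|B\le Ce_1^2e_2^2+(d_1+d_2)B$.
\end{proof}

\begin{lemma}\label{l:flux}
Let $v$ be smooth on $I\times\R$, with Fourier support in $|\xi-\xi_0|\le\ell\le|\xi_0|/4$. Let $\beta$ be real, and let $F=(\partial_t+\beta\pa+\frac12\beta_\alpha+i|D|^{3/2})v$. Then $v$ is a $(c,d)$-wave of size $e$, where for any $t_0\in I$,
\[
c=\tfrac32\sgn(\xi_0)|\xi_0|^{1/2},\qquad d=C\ell|\xi_0|^{-1/2}+\|\beta\|_{L^\infty},\qquad e^2\lesssim\|v(t_0)\|_{L^2_\alpha}^2+\|vF\|_{L^1}.
\]
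\end{lemma}

\begin{proof}
We have $\partial_t|v|^2+\pa(j_0+\beta|v|^2)=2\re(\bar vF)$, where $j_0$ is the Hermitian form in $v$ with symbol
\[
\frac{|\xi|^{3/2}-|\xi'|^{3/2}}{\xi-\xi'}.
\]
Subtract $c$ from this symbol and cut off smoothly to $|\xi-\xi_0|,|\xi'-\xi_0|\le2\ell$. The resulting kernel has $L^1$ norm $O(\ell|\xi_0|^{-1/2})$. Now use $|v(\alpha+h)v(\alpha+h')|\le\frac12(|v(\alpha+h)|^2+|v(\alpha+h')|^2)$.
\end{proof}

\subsection{Norms and function spaces}
Let $\mathcal W_\mu$ be the set of $(0,\mu^{1/2})$-waves of size one with $\|v\|_{L^4}\le\mu^{1/8+\epsilon}$. Define
\[
\|f\|_S=\sup_\mu\sup_{v\in\mathcal W_\mu}\mu^{-r}\|fv\|_{L^2},\qquad
\|f\|_Y=\|f\|_{L^\infty}+\sup_{\|f'\|_S\le1}\|ff'\|_{L^2}.
\]
These play the roles of a local smoothing norm and a maximal function norm. From the definitions, $\|f\|_S\le\|f\|_{L^4}$, and $\|v\|_Y\le\|v\|_{L^\infty}+\mu^r$ for $v\in\mathcal W_\mu$. Moreover,
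\begin{equation}\label{holder}
\|ff'\|_{L^2}\le\|f\|_Y\|f'\|_S,\qquad\|ff'\|_Z\le\|f\|_Y\|f'\|_Z\quad(Z=E,S,Y).
\end{equation}
The dyadic solution and source norms are
\[
\|f\|_{X_\lambda}=\|f\|_E+\lambda^{1/4}\|f\|_S+\lambda^{-r}\|f\|_Y,\qquad
\|F\|_{N_\lambda}=\lambda^{-1/2}\|F\|_{L^2}+\sup_{\|f\|_{X_\lambda}\le1}\|fF\|_{L^1}.
\]
Finally, $\|f\|_{X^\sigma}^2=\sum_\lambda\lambda^{2\sigma}\|f_\lambda\|_{X_\lambda}^2$.

All these norms are invariant under spatial translations. Except for the last one, they are also monotone in $|f|$, and convolution with an integrable kernel is bounded on them.

The norms $E,S,Y$ are built from suprema of weighted $L^2$ norms and from $L^\infty$. Hence $(\int|f(\cdot+h)|^2d\mathfrak p(h))^{1/2}$ is bounded by $f$ in each of them. With the Cauchy-Schwarz inequality, this gives
\begin{equation}\label{bern}
\|P_\lambda(ff')\|_Z\lesssim\lambda^{1/2}\|f\|_E\|f'\|_Z\qquad(Z=E,S,Y,L^2).
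\end{equation}

\begin{lemma}\label{l:short}
Let $f$ be smooth on $I\times\R$, $|I|\le1$, with Fourier support in $|\xi|\lesssim\lambda$. Then
\[
\|f\|_{X_\lambda}\lesssim\big(1+|I|^{1/4}\lambda^{1/2}\big)\big(\|f\|_E+\|f_t\|_{L^1_tL^2_\alpha}\big).
\]
\end{lemma}

\begin{proof}
Bernstein's inequality gives $\|f\|_{L^4}\lesssim|I|^{1/4}\lambda^{1/4}\|f\|_E$ and $\|f\|_{L^\infty}\lesssim\lambda^{1/2}\|f\|_E$. The first bound controls the $S$ norm. Also, $f$ is a $(0,0)$-wave, with $j=0$. Dividing $f$ by a multiple of the right side therefore produces an element of $\mathcal W_1$, which controls the $Y$ norm.
\end{proof}

\subsection{Estimates for products and bilinear forms}

\begin{lemma}
For functions on $[0,T]\times\R$ with $T\le1$,
\begin{gather}
\|P_\lambda(f_\mu f'_\nu)\|_{X_\lambda}+\max(\mu,\nu)^{1/4}\|f_\mu f'_\nu\|_{L^2}\lesssim\min(\mu,\nu)^r\|f_\mu\|_{X_\mu}\|f'_\nu\|_{X_\nu},\label{prod}\\
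\|F\|_{N_\lambda}\lesssim\|F\|_{L^2}\le T^{1/2}\|F\|_E,\qquad\|fF\|_{N_\lambda}\lesssim\lambda^{-1/4}\|f\|_Y\|F\|_{L^2},\label{N1}\\
\|P_\lambda(fF)\|_{N_\lambda}\lesssim\lambda^{-1/4}\min(\lambda,\mu)^r\|f\|_{X_\mu}\|F\|_{L^2}.\label{N2}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{prod}, put the factor of lower frequency in $Y$ and use \eqref{holder}. This suffices except for the $X_\lambda$ norm when $\lambda\ll\mu\sim\nu$. In that case use \eqref{bern}, together with $\|f'\|_{X_\lambda}\le(\nu/\lambda)^r\|f'\|_{X_\nu}$.

The bounds \eqref{N1} follow from the definitions and \eqref{holder}. They give \eqref{N2} when $\mu\le\lambda$. When $\mu>\lambda$, every test function $f'$ with $\|f'\|_{X_\lambda}\le1$ satisfies
\[
\|ff'\|_{L^2}\le\|f\|_S\|f'\|_Y\le\mu^{-1/4}\lambda^r\|f\|_{X_\mu}.
\]
This bounds the second part of the $N_\lambda$ norm, and \eqref{bern} bounds the first.
\end{proof}

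A \emph{block of size $K$} with frequencies $(\mu,\nu;\lambda)$ is a bilinear multiplier whose symbol $\mathfrak m$ is supported where $\xi_1$, $\xi_2$ and $\xi_1+\xi_2$ have dyadic sizes $\mu$, $\nu$ and $\lambda$. Let $\lmin$ and $\lmax$ be the smallest and the largest of these sizes, and use the two corresponding frequencies as coordinates. We require
\[
|\partial_{\min}^j\partial_{\max}^k\mathfrak m|\lesssim K\lmin^{-j}\lmax^{-k},\qquad j+k\le10.
\]
By Fourier inversion, a block has the form
\begin{equation}\label{kernel}
\begin{gathered}
B(f,f')=\iint\mathcal K(h_1,h_2)f(\cdot+h_1)f'(\cdot+h_2)\,dh_1dh_2,\\
\iint|\mathcal K|\lesssim K,\qquad\iint|\mathcal K|\,(\mu|h_1|+\nu|h_2|)\lesssim K\lmax/\lambda .
\end{gathered}
\end{equation}
By translation invariance, it satisfies the same estimates as $K$ times a product. When one argument has the lowest frequency $1$ and the symbol contains $|D|$ or $H$, we only use the $E$ norm and Bernstein's inequality, and no smoothness at the origin is needed.

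\end{document}
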